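\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\ep{\varepsilon}
\def\cH{\mathcal H}
\def\cC{\mathcal C}
\def\cQ{\mathcal Q}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\dv{\operatorname{div}}
\def\re{\operatorname{Re}}

\begin{document}
\title[Spiraling free boundaries for the $p$-Laplacian]{Spiraling free boundaries and nonhomogeneous blow ups in the obstacle problem for the $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Obstacle problem, $p$-Laplacian, blow up limits, monotonicity formula.
\\ \indent 2020 {\it Mathematics Subject Classification.} 35R35, 35J92, 35B44, 35B32}

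\begin{abstract}
We show that blow ups in the obstacle problem $\Delta_pu=\chi_{\{u>0\}}$ need be neither homogeneous nor unique. For every $p\ne4/3$ close to $4/3$, in all sufficiently large dimensions, we construct a solution that is invariant under a dilation composed with a rotation. Its contact set has positive density at the origin and no blow up of that set is a cone. As an application, no monotonicity formula of Weiss type can hold for these exponents and dimensions.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the obstacle problem for the $p$-Laplacian: $u\ge0$ and
\begin{equation}\label{P}\tag{$P$}
\Delta_pu:=\dv(|\nabla u|^{p-2}\nabla u)=\chi_{\{u>0\}}
\end{equation}
in a domain of $\R^N$, with $1<p<\infty$. Its solutions are the nonnegative local minimizers of the convex energy $\int\frac1p|\nabla u|^p+u$. If the origin lies on the free boundary $\partial\{u>0\}$, the rescalings
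\[
u_s(x)=s^{-\beta}u(sx),\qquad \beta=\frac p{p-1},
\]
are locally precompact as $s\to0$, by \cite{KKPS}. Their limits are the \emph{blow ups} of $u$.

For $p=2$ the blow up at each free boundary point is unique and homogeneous \cite{C1,C2}. Homogeneity can be read off from the monotonicity formula of Weiss \cite{W}, which is the basis of much of the finer theory. For $p\ne2$ the equation has the same invariance under dilations and rotations, but no such formula has been found. To our knowledge it was open whether one exists, and whether blow ups are always homogeneous, or unique.

\medskip

We answer the three questions in the negative. More precisely, let $N$ be large and let $p\ne4/3$ be close to $4/3$. We construct a solution to \eqref{P} in $\R^N$ such that
\[
u(\tfrac12Rx)=2^{-\beta}u(x)
\]
for a rotation $R$, and whose contact set $\{u=0\}$ has positive density at the origin but is not a cone (Theorem \ref{main}). This solution has a continuum of blow ups at the origin and none of them is homogeneous (Theorem \ref{blowups}). It follows that there is no Weiss formula (Corollary \ref{noweiss}).

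Our dimension and our range of exponents are not explicit. We make no claim about low dimensions, about other values of $p$, or about the Bernoulli problem.

\medskip

The main tool is the nonhomogeneous blow up of Alt and Caffarelli \cite{AC}, extended to quasilinear equations in \cite{ACF,DP}. Lederman and Wolanski \cite{LW} use it for the Bernoulli problem with a degenerate operator and a right hand side. One divides the difference between a solution and a model solution by its size. A lower bound for the gradient outside a thin layer leads to a linear anisotropic equation for the limit, and barriers carry the information across the layer.

In \cite{LW} the model is a half plane solution and the outcome is regularity. Here the model is the cylindrical solution $|y|^\beta$, where $x=(y,z)$, and we take the expansion one order further. For $\beta=4$ the linear equation has polynomial solutions of the same degree as the model. A quadratic vector field governs how these change from one scale to the next. In suitable dimensions this field has a rotating orbit, and degree theory turns the orbit into an exact solution.

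\medskip

Earlier work on \eqref{P} with $p\ne2$ concerns the growth of solutions and the size of the free boundary: porosity in \cite{KKPS}, and Hausdorff measure and rectifiability in \cite{LS,CLRT}. See \cite{AU,YZ} for recent extensions. For the obstacle $-|x|^2$, which leads to a different problem, Figalli, Krummel and Ros-Oton \cite{FKR} found homogeneous solutions with corners. For quasilinear Bernoulli problems, where a monotonicity formula is also missing, the singular set has recently been estimated in \cite{DNY}.

The construction closest to ours is that of Savin and Yu \cite{SY}. They obtain a cone for the semilinear Alt--Phillips problem by bifurcation from a cylindrical one. In their setting the Weiss formula holds and excludes spirals. Spiraling interfaces are known to occur when the right hand side is not Dini continuous \cite{B}; see also \cite{AK}. In our example the right hand side is constant. Finally, the appearance of rotating waves when two angular modes in ratio $1:2$ are coupled with opposite signs is well known in equivariant bifurcation theory \cite{AGH,PJ}.

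\medskip

The paper is arranged as follows. Section 2 analyzes solutions close to the cylindrical one. Section 3 solves the resulting finite dimensional equation. Section 4 contains the main theorems, and Section 5 the application to monotonicity formulas.

\subsection{Preliminaries on solutions to the obstacle problem}\label{prelim}

After multiplying $u$ by a constant, we may replace \eqref{P} by
\begin{equation}\label{Pk}
\Delta_pu=k\chi_{\{u>0\}},\qquad u\ge0,
\end{equation}
with any $k>0$. Solutions are continuous, belong to $W^{1,p}_{\rm loc}$ and satisfy the equation weakly. We use the following known facts. All constants are uniform for $p$ near $4/3$.

\begin{enumerate}
\item[(F1)] Bounded functions with bounded $p$-Laplacian satisfy interior $C^{1,\gamma}$ estimates \cite{DB,T}. The estimates hold up to a smooth portion of the boundary on which the data are $C^2$ \cite{L}.
\item[(F2)] Let $u$ solve \eqref{Pk} in a bounded domain, and let $u$ and $W\in W^{1,p}_{\rm loc}$ be continuous up to the boundary. If $\Delta_pW\ge k$ and $W\le u$ on the boundary, then $W\le u$. If $\Delta_pW\le k$ and $W\ge u$ on the boundary, then $W\ge u$, provided that $W\ge0$ or $|\{u=0\}|=0$. These are cases of the comparison principle for $\Delta_p$.
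\item[(F3)] In an ellipsoid, \eqref{Pk} has a unique solution for any continuous nonnegative boundary data. The map from data to solutions does not increase distances in the supremum norm. (The variational solution satisfies \eqref{Pk} because its free boundary has measure zero \cite{KKPS}. The rest follows from (F1), (F2) and approximation of the data.)
\end{enumerate}

\subsection{Assumptions}

\noindent{\bf Assumptions on the dimension.} We let $M\ge18$ be an integer, to be fixed in Section 3, and
\[
k=M+2,\qquad d=3M+2,\qquad x=(y,z)\in\R^k\times\R^d .
\]
The constant in \eqref{Pk} is this $k$.

\medskip
\noindent{\bf Assumptions on $p$.} We let $0<|\ep|\le1/10$ and
\[
\beta=4+\ep,\qquad p=\frac\beta{\beta-1},\qquad m=p-1=\frac1{3+\ep}.
\]
Then $U=|y|^\beta/\beta$ solves \eqref{Pk}, since $|\nabla_xU|^{p-2}\nabla_xU=(y,0)$.

\subsection{Notation}\

$\bullet$ $\rho=|y|$, \ $\zeta=\sqrt m\,z=(w,\zeta')\in\R^2\times\R^{3M}$, \ $r^2=\rho^2+|\zeta|^2$. The \emph{axis} is $\{\rho=0\}$.

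$\bullet$ $B=\{r<1\}$ and $S=\{r=1\}$. In the variable $x$, $B$ is an ellipsoid.

$\bullet$ A function is \emph{symmetric} if it depends only on $\rho$, $w$ and $|\zeta'|$. We view it as a function of $(\rho,\zeta)$, and $\nabla$, $\dv$ refer to these variables. The operators $\nabla_x$, $\Delta_x$, $\Delta_p$ refer to $x$.

$\bullet$ $\cC$ is the space of continuous symmetric functions on $S$, with the supremum norm $\|\cdot\|$.

$\bullet$ $R_\theta$ rotates $w$ by the angle $\theta$, and $\partial_\theta f=\frac d{d\theta}\big|_{\theta=0}f\circ R_\theta$.

$\bullet$ $d\mu_\ep=\rho^{M-1-\ep}d\rho\,d\zeta$, and $\sigma_\ep$ is the corresponding surface measure on $S$. Also $D_\ep=M+d-\ep$ and
\[
L_\ep=\partial_\rho^2+\frac{M-1-\ep}\rho\,\partial_\rho+\Delta_\zeta .
\]
Here $\ep=0$ is allowed. Note that $L_0$ is the Laplacian of $\R^M\times\R^d$ acting on functions that are radial in the first factor. The terms \emph{harmonic} and \emph{Poisson integral} refer to that space.

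$\bullet$ $\cH$ is the space of symmetric harmonic polynomials that are homogeneous of degree $4$. We identify it with a subspace of $\cC$. The orthogonal projection of $L^2(\sigma_0)$ onto $\cH$ is $\Pi$; it extends to $L^1(\sigma_0)$.

\section{Solutions close to the cylindrical solution}

Given $\phi\in\cC$, let $u$ be the solution to \eqref{Pk} in $B$ with $u=(U+\ep\phi)^+$ on $S$, and set
\[
v=v[\ep,\phi]=\frac{u-U}\ep .
\]
By (F3), $v$ is symmetric and $|v|\le\|\phi\|$. In this section we describe $v$ as $\ep\to0$.

We first show that the equation does not degenerate outside a thin tube.

\begin{lemm}\label{grad}
Let $\|\phi\|\le A$. There are $\Lambda$ and $C$, depending only on $A$ and $M$, with the following properties.
\begin{enumerate}
\item $\rho|\nabla v|+\rho^2|D^2v|\le C$ in $\{r\le3/4,\ \rho^\beta\ge\Lambda|\ep|\}$.
\item Assume also that
\begin{equation}\label{adm}
\phi\mbox{ is }C^2\mbox{ and }\ \rho|\nabla_S\phi|+\rho^2|D_S^2\phi|\le A\quad\mbox{on }S\cap\{\rho^\beta>A|\ep|\}.
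\end{equation}
Then in $\overline B\cap\{\rho^\beta\ge\Lambda|\ep|\}$ we have $u>0$, $v\in C^1$,
\[
\rho|\nabla v|\le C\qquad\mbox{and}\qquad|\ep|\rho^{1-\beta}|\nabla v|\le1/2 .
\]
For each $\tau>0$, $v$ is bounded in $C^{1,\gamma}(\overline B\cap\{\rho\ge\tau\})$ uniformly for small $\ep$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $x_1\in\overline B$ be a point at which $\rho=\rho_1$, with $\rho_1^\beta\ge\Lambda|\ep|$. Put
\[
\hat u(x)=\rho_1^{-\beta}u(x_1+\rho_1x)\qquad\mbox{for }|x|<1/8,\quad x_1+\rho_1x\in\overline B,
\]
and define $\hat U$ in the same way. The function $\hat U$ is smooth with uniform bounds, and both $\hat U$ and $|\nabla_x\hat U|$ are bounded below by a positive constant. Moreover
\[
|\hat u-\hat U|\le A|\ep|\rho_1^{-\beta}\le A/\Lambda .
\]
So $\hat u>0$ and $\Delta_p\hat u=k=\Delta_p\hat U$ if $\Lambda$ is large. In case (2), the boundary values of $\hat u-\hat U$ on the rescaled portion of $S$ have $C^2$ norm at most $C|\ep|\rho_1^{-\beta}$.

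By (F1), $\hat u$ is bounded in $C^{1,\gamma}$ for $|x|<1/10$. By interpolation, $|\nabla_x\hat u-\nabla_x\hat U|\le\frac12|\nabla_x\hat U|$ there if $\Lambda$ is large. Hence $\hat u-\hat U$ solves a homogeneous, linear, uniformly elliptic equation in divergence form with $C^\gamma$ coefficients. By \cite[Section 8.11]{GT}, its $C^{1,\gamma}$ norm for $|x|<1/12$ is at most $C|\ep|\rho_1^{-\beta}$.

Scaling back gives (2). For the second inequality we enlarge $\Lambda$, which does not change $C$. In case (1), interior Schauder estimates bound $\hat u$ in $C^{2,\gamma}$. The coefficients are then $C^{1,\gamma}$, and the estimate for $\hat u-\hat U$ holds in $C^{2}$.
\end{proof}

Next we use barriers to control $u$ inside the tube. Along a sequence $\ep_j$ we omit the index from $\beta$, $p$ and $U$.

\begin{lemm}\label{barrier}
Let $\ep_j\to0$, and let $u_j$ solve \eqref{Pk} in $B$. Assume that the functions $g_j=(u_j-U)/|\ep_j|$ satisfy $|g_j|\le A$. Assume also that they converge, locally uniformly in $B\cap\{\rho>0\}$, to a function $g\in C(B)$. Let $x_j\to x_0\in B$ in the variables $(y,\zeta)$. Then
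\begin{equation}\label{halflim}
g(x_0)\le\liminf g_j(x_j)\le\limsup g_j(x_j)\le g(x_0)^+ .
\end{equation}
If $x_0$ lies on the axis and $g(x_0)<0$, then for every neighborhood $O$ of $x_0$ we have $|O\cap\{u_j=0\}|>0$ for large $j$.
\end{lemm}

\begin{proof}
We may assume that $x_0=(0,\zeta_0)$. Fix $\eta>0$. Take $\kappa>0$ so small that $\{\rho\le\kappa,\ |\zeta-\zeta_0|\le\kappa\}$ lies in $B\cap O$ and $|g-g(x_0)|\le\eta$ on this set. Write $\delta=|\ep_j|$ and
\[
\Theta=2A\Big(\frac{|\zeta-\zeta_0|}\kappa\Big)^\beta,\qquad s=\Lambda\delta\rho^{1-\beta},
\]
with $\Lambda$ to be chosen. Define $V_\pm(\rho)$ by $V_\pm(0)=0$ and
\[
V_-'=\rho^{\beta-1}(1+s),\qquad V_+'=q^{\beta-1},\quad q=\rho(1-s)^+ .
\]
Both functions are convex and nondecreasing, and $|V_\pm-U|\le4\Lambda\delta\rho$. Let $W_\pm=V_\pm\pm\delta\Theta$. We claim that, for $\Lambda$ large and then $j$ large,
\begin{equation}\label{subsuper}
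\Delta_pW_+\le k\le\Delta_pW_-\quad\mbox{in }B .
\end{equation}
We use the formula
\[
\Delta_pW=|\nabla_xW|^{p-2}\big(\Delta_xW-(2-p)W_{\nu\nu}\big),\qquad\nu=\frac{\nabla_xW}{|\nabla_xW|},
\]
the convexity of $\Theta$, and $0<2-p\le0.7$. The constants $C$ below do not depend on $\Lambda$ or $j$.

For $W_-$ and $\rho>0$ we have $|\nabla_xW_-|\le\rho^{\beta-1}(1+s+Cs/\Lambda)$. Also
\[
\Delta_xW_--(2-p)(W_-)_{\nu\nu}\ge mV_-''+\frac{k-1}\rho V_-'-C\delta
\ge\rho^{\beta-2}\big(k+(k-1)s-Cs/\Lambda\big).
\]
Thus, for large $\Lambda$,
\[
\Delta_pW_-\ge\frac{k+(k-2)s}{(1+\frac87s)^{0.7}}\ge\frac{k+(k-2)s}{1+0.8s}\ge k .
\]

For $W_+$, the choice of the exponent in $\Theta$ gives
\[
J:=\delta|\nabla_xW_+|^{p-2}\Delta_x\Theta\le C\delta^m\quad\mbox{wherever }\nabla_xW_+\ne0 .
\]
Where $s\ge1$ we have $\Delta_pW_+\le J\le k$. Where $s<1$, put $\ell=\delta|\nabla_x\Theta|/|\nabla_xW_+|\le1$. We have $|\nabla_xW_+|^{p-2}\le(V_+')^{p-2}$ and $q'=1+(\beta-2)s$. Therefore
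\[
\Delta_pW_+\le q'+(k-1)\frac q\rho+(\beta-2)q'\ell^2+J\le k-(k+1-\beta)s+7\ell^2+J .
\]
If $s\ge1/2$, this is at most $k$ for large $j$, because $k\ge20$. If $s\le1/2$, then $V_+'\ge\rho^{\beta-1}/16$. Hence $\ell+J\le Cs/\Lambda$, and the same bound holds for large $\Lambda$.

The points left out of these computations lie in $\{\rho=0\}\cup\{\zeta=\zeta_0\}$. This set has codimension at least two and $W_\pm$ are Lipschitz, so \eqref{subsuper} holds weakly in $B$.

Now take $\tau\le\kappa$ with $4\Lambda\tau\le\eta$, and let $Z=\{\rho<\tau,\ |\zeta-\zeta_0|<\kappa\}$. For large $j$,
\[
W_-+\delta(g(x_0)-3\eta)\le u_j\le W_++\delta(g(x_0)^++3\eta)\quad\mbox{on }\partial Z .
\]
On $\{\rho=\tau\}$ this follows from $g_j\to g$, and on $\{|\zeta-\zeta_0|=\kappa\}$ from $\Theta=2A$. By (F2) the inequalities hold in $Z$. Since $\eta$ is arbitrary, we get \eqref{halflim}.

Finally, suppose that $|O\cap\{u_j=0\}|=0$ along a subsequence. Then (F2) allows us to write $g(x_0)$ instead of $g(x_0)^+$ in the upper bound. Evaluating at $x_0$ gives $0\le g(x_0)+3\eta$, so $g(x_0)\ge0$.
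\end{proof}

In order to state the second order expansion we need two definitions.

\begin{defi}
For $h\in\cH$ let
\begin{equation}\label{defN}
\cN(h)=\rho^{-4}\Big[(M-4)|\nabla_\zeta h|^2-(M+2)h_\rho^2+2\rho\,\partial_\rho|\nabla_\zeta h|^2\Big].
\end{equation}
This function is homogeneous of degree $2$ and belongs to $L^1(\sigma_0)$. We define the quadratic map $\cQ:\cH\to\cH$ by
\[
\cQ(h)=\frac{\Pi\,\cN(h)}{3(D_0+6)} .
\]
\end{defi}

\begin{defi}
For $\psi\in\cH$ let $P=\psi(0,\cdot)$ and
\[
\psi_\ep=P-\frac{\rho^2\Delta_\zeta P}{2(M-\ep)}+\frac{\rho^4\Delta_\zeta^2P}{8(M-\ep)(M+2-\ep)} .
\]
Then $L_\ep\psi_\ep=0$ and $\psi_0=\psi$. We define $\Pi_\ep:\cC\to\cH$ by
\[
\int_S(\Pi_\ep f)\,\psi\,d\sigma_0=\int_Sf\,\psi_\ep\,d\sigma_\ep\quad\mbox{for all }\psi\in\cH .
\]
\end{defi}

The operators $\Pi_\ep$ commute with the rotations $R_\theta$, and $\Pi_\ep\to\Pi$ in norm as $\ep\to0$. We can now perform the nonhomogeneous blow up.

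\begin{prop}\label{expansion}
Let $\ep_j\to0$, and let $\phi_j\in\cC$ satisfy $\|\phi_j\|\le A$ and \eqref{adm} with $\ep=\ep_j$. Put $v_j=v[\ep_j,\phi_j]$. For a subsequence, the following hold.
\begin{enumerate}
\item $\phi_j\to\phi$ locally uniformly on $S\cap\{\rho>0\}$, and $v_j\to h$ in $C^1_{\rm loc}(\overline B\cap\{\rho>0\})$. Here $h$ is the Poisson integral of $\phi$.
\item If $h\in\cH$, then
\[
\frac1{\ep_j}\,\Pi_{\ep_j}\big(16\,v_j(\cdot/2)-\phi_j\big)\to-(\log2)\,\cQ(h).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We drop the index $j$. Let $\rho_0=(\Lambda|\ep|)^{1/\beta}$, with $\Lambda$ as in Lemma \ref{grad}. Write vectors as $X=(X_0,X')\in\R\times\R^d$, and set $e_0=(1,0)$ and
\[
\mathcal A(X)=(X_0^2+m|X'|^2)^{\frac{m-1}2}(X_0,mX'),\qquad Y(X)=(|X|^2,\,2X_0X').
\]
In $\{\rho>\rho_0\}$ the equation $\Delta_pu=\Delta_pU$ reads $\dv\big(\rho^{k-1}[\mathcal A(\nabla u)-\mathcal A(\nabla U)]\big)=0$. The map $\mathcal A$ is homogeneous of degree $m$, and
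\[
\mathcal A(e_0+X)=e_0+mX-\frac{m(1-m)}2Y(X)+O(|X|^3)\quad\mbox{for }|X|\le1/2 .
\]
Since $\nabla u=\rho^{\beta-1}(e_0+\ep\rho^{1-\beta}\nabla v)$, we obtain
\begin{equation}\label{eqv}
\dv\big(\rho^{M-1-\ep}(\nabla v-\ep F)\big)=0\quad\mbox{in }B\cap\{\rho>\rho_0\},
\end{equation}
where
\[
F=\frac{1-m}2\rho^{1-\beta}Y(\nabla v)+O\big(|\ep|\rho^{2-2\beta}|\nabla v|^3\big).
\]
By Lemma \ref{grad}, in this region
\begin{equation}\label{boundF}
|F|\le C\rho^{-1-\beta},\qquad|\nabla v|+|\ep F|\le C/\rho .
\end{equation}

(1) The convergence follows from Lemma \ref{grad}. By \eqref{eqv}, the limit $h$ is harmonic off the axis. It is bounded and equals $\phi$ on $S\cap\{\rho>0\}$. By the maximum principle, the difference between $h$ and the Poisson integral of $\phi$ lies between $\pm\eta\rho^{2-M}$ for every $\eta>0$. So it vanishes.

(2) Fix $\psi\in\cH$, write $D=D_\ep$, and let
\[
\Psi_\ep=G_\ep(r)\psi_\ep,\qquad G_\ep(r)=\min\{r^{-D-6},2^{D+6}\}-1 .
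\]
This function is Lipschitz, vanishes on $S$, and satisfies $L_\ep\Psi_\ep=0$ for $r\ne1/2$. Let $f\in C^1(\overline B)$ vanish near the axis. Integration by parts gives
\begin{equation}\label{green}
\int_B\nabla f\cdot\nabla\Psi_\ep\,d\mu_\ep=(D+6)\int_S\big(16f(\cdot/2)-f\big)\psi_\ep\,d\sigma_\ep .
\end{equation}

Take a smooth cutoff $\chi(\rho)$ that vanishes for $\rho\le2\rho_0$, equals $1$ for $\rho\ge3\rho_0$, and satisfies $|\chi'|\le2/\rho_0$. We test \eqref{eqv} with $\chi\Psi_\ep$ and apply \eqref{green} to $f=\chi v$.

By \eqref{boundF}, all terms containing $\chi'$ are $O(\rho_0^{M-2-\ep})$. The same bound holds for the errors made on the right of \eqref{green} when we remove $\chi$ and replace $v|_S$ by $\phi$. Since $M-2-\ep=k-\beta$ and $k\ge20$, these terms are $o(\ep)$. Therefore
\[
\frac{D+6}\ep\int_S\big(16v(\cdot/2)-\phi\big)\psi_\ep\,d\sigma_\ep=\int_B\chi\,F\cdot\nabla\Psi_\ep\,d\mu_\ep+o(1).
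\]

By \eqref{boundF}, $\chi\rho^{M-1-\ep}|F|$ is bounded. Hence the right hand side converges to
\[
\frac13\int_B\rho^{-3}\,Y(\nabla h)\cdot\nabla\Psi_0\,d\mu_0 .
\]
From $L_0h=0$ we get $\dv Y(\nabla h)=2\partial_\rho|\nabla_\zeta h|^2-2(M-1)h_\rho^2/\rho$, and so
\[
\rho^{1-M}\dv\big(\rho^{M-4}Y(\nabla h)\big)=\cN(h).
\]
After an integration by parts the limit becomes
\[
-\frac13\int_0^1r^{D_0+5}G_0(r)\,dr\int_S\cN(h)\psi\,d\sigma_0=-\frac{\log2}3\int_S\cN(h)\psi\,d\sigma_0 .
\]
This proves (2).
\end{proof}

\section{Rotating solutions of the reduced equation}

In this section we fix $M$ and find a zero of the map
\[
\mathcal G(h,\omega)=\cQ(h)-h-\omega\,\partial_\theta h,\qquad(h,\omega)\in\cH\times\R .
\]
We first solve the equation obtained in the limit $M\to\infty$.

Give $(w,\xi)\in\R^2\times\R$ the standard Gaussian measure. Let $\Pi_l$ be the orthogonal projection onto the Hermite polynomials of degree $l$ in $w$. Let $\cH_\infty$ be the nine dimensional space of the functions
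\[
f=f_4(w)+\xi f_2(w)+f_0(\xi^2-1),\qquad\Pi_lf_l=f_l .
\]
Define $\cQ_\infty(f)$ as the orthogonal projection onto $\cH_\infty$ of
\[
\tfrac12\big(|\nabla_wf|^2-f_\xi^2\big).
\]
The minus sign is what will produce the rotation.

We use the complex Hermite polynomials $H_{ab}$. Here $H_{ab}$ has leading term $Z^a\bar Z^b$, where $Z=(w_1+iw_2)/\sqrt2$. They satisfy $\partial_\theta H_{ab}=i(a-b)H_{ab}$ and Wick's formula
\begin{equation}\label{wick}
H_{ab}H_{ce}=\sum_{l,n\ge0}l!\,n!\binom al\binom el\binom bn\binom cn H_{a+c-l-n,\;b+e-l-n}.
\end{equation}
We introduce coordinates $E,a,g\in\mathbb C$ and $\tau,b,\alpha\in\R$ on $\cH_\infty$ by
\[
f_4=\frac{2\re(EH_{40})+\tau H_{22}}{24}+2\re(gH_{31}),\qquad
f_2=\frac{2\re(aH_{20})+\alpha H_{11}}{\sqrt{12}},\qquad f_0=\frac b2 .
\]
A zero of a map is called \emph{nondegenerate} if the derivative there is invertible.

\begin{lemm}\label{limiteq}
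The map $(f,\omega)\mapsto(\cQ_\infty(f)-f-\omega\partial_\theta f,\ \operatorname{Im}a)$ has a nondegenerate zero at
\begin{equation}\label{point}
\omega=\frac1{4\sqrt3},\quad E=-\frac14+2i\omega,\quad\tau=\frac12,\quad a=\sqrt{\frac7{24}},\quad b=-\frac76,\quad g=\alpha=0 .
\end{equation}
\end{lemm}

\begin{proof}
For Hermite polynomials of degrees $l_1$ and $l_2$ one has
\[
\Pi_l(\nabla f_{l_1}\cdot\nabla f_{l_2})=\tfrac12(l_1+l_2-l)\,\Pi_l(f_{l_1}f_{l_2}).
\]
We mark the components of $\cQ_\infty(f)$ with a prime. Since $f_\xi=f_2+2f_0\xi$, we find
\[
f_4'=\Pi_4\big(f_4^2-\tfrac12f_2^2\big),\qquad f_2'=2\Pi_2(f_4f_2)-2f_0f_2,\qquad f_0'=\Pi_0(f_2^2)-2f_0^2 .
\]
Formula \eqref{wick} gives
\begin{align*}
&\Pi_4(H_{40}H_{22})=12H_{40},&&\Pi_4(H_{40}H_{04})=72H_{22},&&\Pi_4(H_{22}^2)=20H_{22},\\
&\Pi_4(H_{22}H_{31})=18H_{31},&&\Pi_4(H_{40}H_{13})=36H_{31},&&\Pi_0(H_{20}H_{02})=2,\\
&\Pi_2(H_{40}H_{02})=12H_{20},&&\Pi_2(H_{22}H_{20})=2H_{20},\\
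&\Pi_2(H_{22}H_{11})=4H_{11},&&\Pi_2(H_{31}H_{02})=6H_{11}.
\end{align*}
Put $\Omega=2\omega$. The equation $\cQ_\infty(f)=f+\omega\partial_\theta f$ becomes
\begin{align}
(1+2i\Omega)E&=\tau E-a^2,\label{e1}\\
(1+i\Omega)a&=E\bar a+(\tau/6-b)a,\label{e2}\\
\tau&=\tfrac56\tau^2+6|E|^2-2|a|^2,\label{e3}\\
b&=\tfrac23|a|^2-b^2,\label{e4}\\
(1+i\Omega)g&=\tfrac32\tau g+3E\bar g-\tfrac1{12}a\alpha,\label{e5}\\
\alpha&=(\tau/3-b)\alpha+24\re(g\bar a).\label{e6}
\end{align}
In \eqref{e1}--\eqref{e4} we have omitted terms that are quadratic in $(g,\alpha)$. At $g=\alpha=0$ the derivative of the system is block diagonal, so we treat the two blocks separately.

Consider \eqref{e1}--\eqref{e4} in the region where $a$ is real and positive and $\Omega>0$. Equation \eqref{e2} says that
\[
E=X+i\Omega,\qquad X=1-\tau/6+b .
\]
Then \eqref{e1} reads $(1-\tau+2i\Omega)(X+i\Omega)=-a^2$. Its imaginary part gives $X=(\tau-1)/2$, that is, $b=\frac23\tau-\frac32$. Its real part gives $a^2=2(X^2+\Omega^2)=2|E|^2$. Now \eqref{e3} gives $a^2=\tau-\frac56\tau^2$, and \eqref{e4} reduces to
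\[
\tau^2-2\tau+\tfrac34=0 .
\]
The root $\tau=1/2$ yields $a^2=7/24$, $X=-1/4$ and $\Omega^2=1/12$, which is \eqref{point}. This root is simple. At each step of the elimination we solved for one variable with nonzero derivative, because $a\ne0$ and $\Omega\ne0$. So the first block is invertible.

In the second block write $g=g_1+ig_2$. At \eqref{point}, equation \eqref{e6} gives $\alpha=-72ag_1$. Then \eqref{e5} becomes
\[
\tfrac34g_1+4\Omega g_2=0,\qquad2\Omega g_1+\tfrac12g_2=0 .
\]
The determinant is $\frac38-8\Omega^2=-\frac7{24}\ne0$.
\end{proof}

\begin{prop}\label{rotating}
If $M$ is large, there are $h_*\in\cH$, $\omega_*>0$ and a linear functional $\ell$ on $\cH$ such that
\begin{enumerate}
\item $(h_*,\omega_*)$ is a nondegenerate zero of $(h,\omega)\mapsto(\mathcal G(h,\omega),\ell(h))$;
\item $h_*$ takes both signs on the plane $\{\rho=0,\ \zeta'=0\}$.
\end{enumerate}
\end{prop}

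\begin{proof}
Let $\E$ denote the standard Gaussian expectation on $\R^M\times\R^d$. Define $\cQ_M:\cH\to\cH$ by
\[
\E[\cQ_M(h)\psi]=\frac M2\,\E[\cN(h)\psi]\quad\mbox{for all }\psi\in\cH .
\]
Both integrands are homogeneous, so $\cQ_M$ is a positive multiple of $\cQ$. After multiplying $h$ by a positive constant, it suffices to prove the statement for $\cQ_M$.

We use the variables
\[
\xi=\frac{|\zeta'|^2-3\rho^2}{\sqrt{24M}},\qquad\lambda=\frac{|\zeta'|^2+\rho^2}{4M}.
\]
Thus
\[
\frac{\rho^2}M=\lambda-\sqrt{\frac3{2M}}\,\xi,\qquad\frac{|\zeta'|^2}M=3\lambda+\sqrt{\frac3{2M}}\,\xi .
\]
Let $\mathcal P_l$ be the space of polynomials in $(w,\xi,\lambda)$ that are homogeneous of degree $l$ when $\xi$ and $\lambda$ are given degree $2$. Then $\cH$ is the kernel of $L_0:\mathcal P_4\to\mathcal P_2$, where
\[
L_0=\Delta_w+\Big(2\lambda-\frac{8\xi}{\sqrt{24M}}\Big)\partial_\xi^2+2\partial_\lambda+\frac1M\big(2\xi\,\partial_\xi\partial_\lambda+\lambda\,\partial_\lambda^2\big).
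\]
As $M\to\infty$ this operator converges to $\Delta_w+2\lambda\partial_\xi^2+2\partial_\lambda$, which maps $\lambda\mathcal P_2$ bijectively onto $\mathcal P_2$. Hence, for large $M$, the monomials of $h\in\cH$ that do not contain $\lambda$ can be prescribed freely. They determine the other coefficients, and these converge as $M\to\infty$.

Let $h$ lie in the kernel of the limit operator, and put $f=h|_{\lambda=1}$. Euler's relation shows that
\[
\Delta_wf-w\cdot\nabla_wf+2(f_{\xi\xi}-\xi f_\xi)+4f=0,
\]
which means that $f\in\cH_\infty$. We may therefore identify $\cH$ with $\cH_\infty$ by matching the monomials of degree $4$ in $(w,\xi)$. This identification commutes with $\partial_\theta$.

We claim that $\cQ_M\to\cQ_\infty$. We have
\[
h_\rho^2=\frac{\rho^2}M\Big(\sqrt{\tfrac32}\,h_\xi-\frac{h_\lambda}{2\sqrt M}\Big)^2,\qquad
|\nabla_\zeta h|^2=|\nabla_wh|^2+\frac{|\zeta'|^2}M\Big(\frac{h_\xi}{\sqrt6}+\frac{h_\lambda}{2\sqrt M}\Big)^2,
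\]
and
\[
\frac1M\,\rho\,\partial_\rho=\frac{\rho^2}M\Big(-\sqrt{\frac3{2M}}\,\partial_\xi+\frac1{2M}\,\partial_\lambda\Big).
\]
Substitution in \eqref{defN} gives
\[
\frac M2\,\cN(h)=\frac12\Big(\frac M{\rho^2}\Big)^2\Big[|\nabla_wh|^2-\lambda h_\xi^2+M^{-1/2}P_M(w,\xi,\lambda)\Big],
\]
where $P_M$ is a polynomial with bounded degree and bounded coefficients.

The variables $\rho^2$ and $|\zeta'|^2$ are independent and chi-squared, with $M$ and $3M$ degrees of freedom. By the central limit theorem, $(w,\xi,\lambda,M/\rho^2)$ converges in law to $(w,\xi,1,1)$ with $(w,\xi)$ standard Gaussian. Each fixed moment of these variables stays bounded as $M\to\infty$. So both sides in the definition of $\cQ_M$ converge, as forms, to those defining $\cQ_\infty$. This proves the claim.

These are quadratic maps on a finite dimensional space, so they converge in $C^1_{\rm loc}$. By Lemma \ref{limiteq} and the implicit function theorem we get (1), with $\ell=\operatorname{Im}a$. The zeros converge to \eqref{point}.

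On the plane in (2) we have $\xi=\lambda=0$. There the normalized polynomials converge to
\[
\tfrac1{24}\big(2\re(EZ^4)+\tau|Z|^4\big).
\]
This function takes both signs, because $2|E|=\sqrt{7/12}>1/2=\tau$.
\end{proof}

From now on $M$, $h_*$, $\omega_*$ and $\ell$ are fixed.

\section{Nonhomogeneous blow ups for problem \eqref{P}}

We look for boundary data that reproduce themselves after one step of zooming in and rotating. For $\phi\in\cC$ and $\omega\in\R$ let
\[
\cR_{\ep,\omega}\phi(x)=2^\beta\,v[\ep,\phi]\big(\tfrac12R_{\ep\omega\log2}\,x\big),\qquad x\in S .
\]
For fixed $\ep$, the map $(\phi,\omega)\mapsto\cR_{\ep,\omega}\phi$ is continuous and compact, by (F1) and (F3).

Its linear counterpart is $T\phi=16\,h(\cdot/2)$, where $h$ is the Poisson integral of $\phi$. The operator $T$ is compact on $\cC$ and multiplies spherical harmonics of degree $l$ by $2^{4-l}$. In particular, for bounded symmetric $\phi$,
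\begin{equation}\label{kernel}
(I-\Pi)(I-T)\phi=0\quad\mbox{if and only if}\quad\phi\in\cH .
\end{equation}

\begin{prop}\label{fixed}
For every small $\ep\ne0$ there are $\phi_\ep\in\cC$ and $\omega_\ep\in\R$ with $\cR_{\ep,\omega_\ep}\phi_\ep=\phi_\ep$. As $\ep\to0$ we have $\omega_\ep\to\omega_*$. The functions $v[\ep,\phi_\ep]$ are uniformly bounded and converge to $h_*$ locally uniformly in $\overline B\cap\{\rho>0\}$.
\end{prop}

\begin{proof}
Let $\mathcal V\subset\cH\times\R$ be an open ball centered at $(h_*,\omega_*)$ whose closure contains no other zero of $(\mathcal G,\ell)$. Let
\[
\mathcal O=\{(\phi,\omega)\in\cC\times\R:\ \|\phi\|<\|h_*\|+1,\ (\Pi\phi,\omega)\in\mathcal V\}.
\]
For $0\le t\le1$ define
\begin{align*}
\mathcal F^\perp_t&=(I-\Pi)\big(\phi-t\,\cR_{\ep,\omega}\phi-(1-t)T\phi\big),\\
\mathcal F^\cH_t&=\frac t{\ep\log2}\,\Pi_\ep\big(\phi-\cR_{\ep,\omega}\phi\big)+(1-t)\,\mathcal G(\Pi\phi,\omega),
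\end{align*}
and $\mathcal F_t(\phi,\omega)=\big(\mathcal F_t^\perp+\mathcal F_t^\cH,\ \ell(\Pi\phi)\big)$. This is a homotopy of compact perturbations of the identity of $\cC\times\R$. At a zero, $\mathcal F_t^\perp$ and $\mathcal F_t^\cH$ vanish separately.

\medskip
(i) \emph{Behavior of the zeros.} Let $\ep_j\to0$ and $t_j\in[0,1]$, and let $(\phi_j,\omega_j)\in\overline{\mathcal O}$ be zeros of the corresponding maps. Write $\cR_j=\cR_{\ep_j,\omega_j}$ and $v_j=v[\ep_j,\phi_j]$. We pass to subsequences freely, and assume that $\omega_j\to\omega$. We have
\begin{equation}\label{decomp}
\phi_j=t_j\cR_j\phi_j+(1-t_j)T\phi_j+b_j,
\end{equation}
where $b_j\in\cH$ is bounded.

By Lemma \ref{grad}(1), the right hand side satisfies \eqref{adm} with a constant independent of $j$. So Proposition \ref{expansion} applies; let $\phi$ and $h$ be the limits it provides.

Then $T\phi_j\to T\phi$ uniformly. Also $\cR_j\phi_j\to T\phi$ boundedly and pointwise off the axis. By \eqref{decomp} and \eqref{kernel}, $\phi=h\in\cH$. Consequently $T\phi=h$ and $b_j\to0$, and both $\Pi\phi_j$ and $\Pi_{\ep_j}\phi_j$ converge to $h$.

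Proposition \ref{expansion}(2) now gives
\[
\Pi_{\ep_j}\cR_j\phi_j=2^{\ep_j}\Big[\Pi_{\ep_j}\phi_j-\ep_j(\log2)\cQ(h)+o(\ep_j)\Big]\circ R_{\ep_j\omega_j\log2}.
\]
Since $\cH$ has finite dimension, it follows that
\[
\frac1{\ep_j\log2}\,\Pi_{\ep_j}(\phi_j-\cR_j\phi_j)\to\cQ(h)-h-\omega\partial_\theta h=\mathcal G(h,\omega).
\]
Hence $\mathcal G(h,\omega)=0$ and $\ell(h)=0$. By the choice of $\mathcal V$, $(h,\omega)=(h_*,\omega_*)$.

We may assume that the $\ep_j$ have the same sign. By \eqref{halflim}, applied to $\pm v_j$,
\[
\limsup\|\cR_j\phi_j\|\le16\max_{r=1/2}|h_*|=\|h_*\| .
\]
Then \eqref{decomp} gives $\limsup\|\phi_j\|\le\|h_*\|$. Thus $(\phi_j,\omega_j)\in\mathcal O$ for large $j$. We conclude that, for small $\ep$, no $\mathcal F_t$ vanishes on $\partial\mathcal O$.

\medskip
(ii) \emph{The degree.} By \eqref{kernel}, the only zero of $\mathcal F_0$ in $\mathcal O$ is $(h_*,\omega_*)$. The derivative of $\mathcal F_0$ there is injective, by \eqref{kernel} and Proposition \ref{rotating}(1). It is a compact perturbation of the identity, so it is invertible. Hence the Leray--Schauder degree of $\mathcal F_0$ in $\mathcal O$ is $\pm1$ (see \cite[Chapter 2]{De}).

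By (i) and homotopy invariance, $\mathcal F_1$ has a zero $(\phi_\ep,\omega_\ep)\in\mathcal O$. The function $\phi_\ep-\cR_{\ep,\omega_\ep}\phi_\ep$ belongs to $\cH$ and is annihilated by $\Pi_\ep$. For small $\ep$ this operator is injective on $\cH$, so the function is zero. The convergence statements follow from (i) with $t_j=1$.
\end{proof}

We can now prove our main result.

\begin{theo}\label{main}
There are an integer $N_0$ and $\delta_0>0$ with the following property. Let $N\ge N_0$ and $0<|p-4/3|<\delta_0$. Then there exist a solution $u$ to \eqref{P} in $\R^N$, with $0\in\partial\{u>0\}$, and a rotation $R$ such that
\begin{enumerate}
\item $u(\frac12Rx)=2^{-\beta}u(x)$ for every $x\in\R^N$;
\item $|\{u=0\}\cap\{|x|<s\}|\ge cs^N$ for some $c>0$ and every $s>0$;
\item neither $\{u=0\}$ nor $\partial\{u>0\}$ is a cone with vertex at the origin.
\end{enumerate}
\end{theo}

\begin{proof}
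Let $N_0=k+d=4M+4$. It is enough to treat $N=N_0$, since we can add variables on which $u$ does not depend. As $\ep$ ranges over a punctured neighborhood of $0$, $p$ ranges over a punctured neighborhood of $4/3$.

Let $u=U+\ep\,v[\ep,\phi_\ep]$ and $R=R_\theta$, where $\theta=\ep\omega_\ep\log2$. The function $\tilde u(x)=2^\beta u(\frac12Rx)$ solves \eqref{Pk} in $2B$. By Proposition \ref{fixed}, $\tilde u=U+\ep\phi_\ep$ on $S$. In particular $U+\ep\phi_\ep\ge0$, so $\tilde u=u$ on $S$. By uniqueness, $\tilde u=u$ in $B$.

Repeating this extension we obtain a solution in $\R^N$, still called $u$, that satisfies (1). Thus $u(0)=0$. Since $u\not\equiv0$, (1) also shows that $0\in\partial\{u>0\}$.

Fix the sign of $\ep$ and let $g=\operatorname{sign}(\ep)\,h_*$. We work in the variables $(y,\zeta)$; this linear change commutes with dilations and with $R$. By Proposition \ref{rotating}(2) there are points $x_\pm$ on the circle
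\[
\{\rho=0,\ \zeta'=0,\ |w|=1/2\}
\]
with $g(x_-)<0<g(x_+)$. Choose $\eta\in(0,1/8)$ such that $g>0$ on the closed ball $O_+$ of center $x_+$ and radius $2\eta$. Let $O_-$ be the ball of center $x_-$ and radius $\eta$. Proposition \ref{fixed} and Lemma \ref{barrier} give, for small $\ep$,
\begin{equation}\label{arms}
u>0\ \mbox{ in }O_+,\qquad|\{u=0\}\cap O_-|>0 .
\end{equation}
The second property and (1) imply (2).

Suppose that $\{u=0\}$ were a cone. By (1) it would be invariant under $R$. For small $\ep$ we have $0<|\theta|<\eta$, because $\omega_\ep\to\omega_*>0$. So some power of $R$ maps $O_-$ into $O_+$, which contradicts \eqref{arms}.

If $\partial\{u>0\}$ were a cone, each open ray from the origin would lie in it or avoid it. Then $\{u=0\}$ would be a cone as well. This proves (3).
\end{proof}

\begin{theo}\label{blowups}
Let $u$ and $R$ be as in Theorem \ref{main}, and let $\Gamma$ be the closure of the group generated by $R$. The blow ups of $u$ at the origin are exactly the functions
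\[
u_s\circ R',\qquad s>0,\quad R'\in\Gamma .
\]
There is a continuum of them. None is homogeneous, and none has a contact set or a free boundary that is a cone with vertex at the origin.
\end{theo}

\begin{proof}
By Theorem \ref{main}(1), $u_{2^{-j}s}=u_s\circ R^{-j}$ for every integer $j$. Every element of the compact group $\Gamma$ is a limit of $R^{-j}$ along some sequence $j\to+\infty$. This gives the description of the blow ups.

By Theorem \ref{main}(3), their contact sets and free boundaries are not cones. So none of them is homogeneous. In particular the continuous curve $s\mapsto u_s$, which consists of blow ups, is not constant.
\end{proof}

\section{Application to monotonicity formulas}

Let $\mathcal S$ be the set of solutions to \eqref{P} in $\R^N$ that have the origin on their free boundary. For $p=2$, Weiss \cite{W} showed that
\[
\mathcal W(u)=\int_{|x|<1}\big(|\nabla u|^2+2u\big)-2\int_{|x|=1}u^2
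\]
has the properties in the next definition.

\begin{defi}
A \emph{Weiss functional} for \eqref{P} is a map $\mathcal W:\mathcal S\to\R$ such that
\begin{enumerate}
\item $\mathcal W$ is invariant under rotations, or continuous under $C^1_{\rm loc}$ convergence;
\item $s\mapsto\mathcal W(u_s)$ is monotone for every $u\in\mathcal S$;
\item this function is constant only if $u$ is homogeneous.
\end{enumerate}
\end{defi}

We do not require $\mathcal W$ to be local or to be given by an integral.

\begin{coro}\label{noweiss}
If $N\ge N_0$ and $0<|p-4/3|<\delta_0$, problem \eqref{P} has no Weiss functional.
\end{coro}

\begin{proof}
Let $\mathcal W$ satisfy (1) and (2), and let $u$ be as in Theorem \ref{main}. If $\mathcal W$ is invariant under rotations, then $\mathcal W(u_{s/2})=\mathcal W(u_s)$ for every $s$. If $\mathcal W$ is continuous, then $\mathcal W(u_s)=\lim_{t\to0}\mathcal W(u_t)$ for every $s$, because $u_s$ is a blow up of $u$ by Theorem \ref{blowups}. In both cases the monotone function $s\mapsto\mathcal W(u_s)$ is constant. Since $u$ is not homogeneous, (3) fails.
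\end{proof}

\begin{thebibliography}{KKPS}

\bibitem[AU]{AU} Y. Alamri, J. M. Urbano, \emph{The two-phase Alt--Phillips problem for quasilinear operators}, arXiv:2604.05245.

\bibitem[AK]{AK} M. Allen, D. Kriventsov, \emph{A spiral interface with positive Alt--Caffarelli--Friedman limit at the origin}, Anal. PDE 13 (2020), 201--214.

\bibitem[AC]{AC} H. W. Alt, L. A. Caffarelli, \emph{Existence and regularity for a minimum problem with free boundary}, J. Reine Angew. Math. 325 (1981), 105--144.

\bibitem[ACF]{ACF} H. W. Alt, L. A. Caffarelli, A. Friedman, \emph{A free boundary problem for quasi-linear elliptic equations}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 11 (1984), 1--44.

\bibitem[AGH]{AGH} D. Armbruster, J. Guckenheimer, P. Holmes, \emph{Heteroclinic cycles and modulated travelling waves in systems with $O(2)$ symmetry}, Phys. D 29 (1988), 257--282.

\bibitem[B]{B} I. Blank, \emph{Sharp results for the regularity and stability of the free boundary in the obstacle problem}, Indiana Univ. Math. J. 50 (2001), 1077--1112.

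\bibitem[C1]{C1} L. A. Caffarelli, \emph{The regularity of free boundaries in higher dimensions}, Acta Math. 139 (1977), 155--184.

\bibitem[C2]{C2} L. A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998), 383--402.

\bibitem[CLRT]{CLRT} S. Challal, A. Lyaghfouri, J. F. Rodrigues, R. Teymurazyan, \emph{On the regularity of the free boundary for quasilinear obstacle problems}, Interfaces Free Bound. 16 (2014), 359--394.

\bibitem[DP]{DP} D. Danielli, A. Petrosyan, \emph{A minimum problem with free boundary for a degenerate quasilinear operator}, Calc. Var. Partial Differential Equations 23 (2005), 97--124.

\bibitem[De]{De} K. Deimling, \emph{Nonlinear Functional Analysis}, Springer, 1985.

\bibitem[DNY]{DNY} A. De Rosa, R. Neumayer, H. Yu, \emph{Singular set estimates in quasilinear Alt--Caffarelli problems}, arXiv:2610.34986.

\bibitem[DB]{DB} E. DiBenedetto, \emph{$C^{1+\alpha}$ local regularity of weak solutions of degenerate elliptic equations}, Nonlinear Anal. 7 (1983), 827--850.

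\bibitem[FKR]{FKR} A. Figalli, B. Krummel, X. Ros-Oton, \emph{On the regularity of the free boundary in the $p$-Laplacian obstacle problem}, J. Differential Equations 263 (2017), 1931--1945.

\bibitem[GT]{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem[KKPS]{KKPS} L. Karp, T. Kilpel\"ainen, A. Petrosyan, H. Shahgholian, \emph{On the porosity of free boundaries in degenerate variational inequalities}, J. Differential Equations 164 (2000), 110--117.

\bibitem[LW]{LW} C. Lederman, N. Wolanski, \emph{Weak solutions and regularity of the interface in an inhomogeneous free boundary problem for the $p(x)$-Laplacian}, arXiv:1702.06998.

\bibitem[LS]{LS} K. Lee, H. Shahgholian, \emph{Hausdorff measure and stability for the $p$-obstacle problem $(2<p<\infty)$}, J. Differential Equations 195 (2003), 14--24.

\bibitem[L]{L} G. M. Lieberman, \emph{Boundary regularity for solutions of degenerate elliptic equations}, Nonlinear Anal. 12 (1988), 1203--1219.

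\bibitem[PJ]{PJ} M. R. E. Proctor, C. A. Jones, \emph{The interaction of two spatially resonant patterns in thermal convection. Part 1. Exact $1:2$ resonance}, J. Fluid Mech. 188 (1988), 301--335.

\bibitem[SY]{SY} O. Savin, H. Yu, \emph{Stable and minimizing cones in the Alt--Phillips problem}, arXiv:2502.18192.

\bibitem[T]{T} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations 51 (1984), 126--150.

\bibitem[W]{W} G. S. Weiss, \emph{A homogeneity improvement approach to the obstacle problem}, Invent. Math. 138 (1999), 23--50.

\bibitem[YZ]{YZ} J. Yu, J. Zheng, \emph{Hausdorff measure of the free boundary for the $p$-obstacle problem with subcritical exponents}, arXiv:2603.23121.

\end{thebibliography}
\end{document}
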